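\documentclass[reqno,letterpaper,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}{Problem}

\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\Pr{\operatorname{\mathbb P}}
\newcommand\exc{\operatorname{exc}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}

\title{The order of the minimum degree of\\ minimal Ramsey graphs for cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $s_r(K_k)$ be the smallest minimum degree of a graph that is minimal with the property that every $r$-coloring of its edges contains a monochromatic $K_k$. Burr, Erd\H{o}s and Lov\'asz determined $s_2(K_k)$ in 1976, but the order of growth in the number of colors has so far been known only for triangles.

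We prove that $s_r(K_k)=\Theta(r^2\log r)$ for every fixed $k\ge3$. We also prove that $s_r(K_k)=O\bigl((kr\log k\log r)^2\bigr)$ uniformly in both parameters, which confirms a conjecture of Bamberg, Bishnoi and Lesgourgues. The main step is an edge-disjoint packing of Erd\H{o}s--Rogers graphs of optimal order. We analyze it by adapting a truncation approach that was developed for the clique chromatic number of random graphs.
\end{abstract}

\section{Introduction}
A basic aim of Ramsey theory is to understand the graphs that force a monochromatic clique in every edge coloring. Their smallest number of vertices is the Ramsey number, which is notoriously hard to estimate. Other parameters are more accessible, and can be unexpectedly small. This paper is about the best-known example, the minimum degree, which is polynomial in both the clique size and the number of colors.

A graph is \emph{$r$-Ramsey for $K_k$} if every coloring of its edges with $r$ colors contains a monochromatic $K_k$, and it is \emph{minimal} if no proper subgraph has this property. We write $s_r(K_k)$ for the smallest minimum degree of a minimal $r$-Ramsey graph for $K_k$. The study of this parameter goes back to Burr, Erd\H{o}s and Lov\'asz~\cite{BEL}, who proved in 1976 that $s_2(K_k)=(k-1)^2$.

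Fox, Grinshpun, Liebenau, Person and Szab\'o~\cite{FGLPS} took up the problem of determining how $s_r(K_k)$ grows with $r$. For fixed $k\ge3$ they showed that
\[
\Omega\Bigl(\frac{r^2\log r}{\log\log r}\Bigr)\;\le\; s_r(K_k)\;\le\; O\Bigl(r^2(\log r)^{8(k-1)^2}\Bigr),
\]
with sharper estimates for $k=3$. Guo and Warnke~\cite{GW} completed the triangle case by a semi-random packing argument, obtaining $s_r(K_3)=\Theta(r^2\log r)$. For fixed $k\ge4$, Attwa, Mattheus, Szab\'o and Verstra\"ete~\cite{AMSV} lowered the upper bound to $O(r^2(\log r)^2)$, but the order of magnitude remained open.

A second line of work lets $k$ grow as well. H\`an, R\"odl and Szab\'o~\cite{HRS} proved that $s_r(K_k)=O((r\log r)^3(k\log k)^2)$ when $k$ is large in terms of $r$. Bamberg, Bishnoi and Lesgourgues~\cite{BBL} proved the uniform bound $O(k^5r^{5/2})$, and conjectured that $s_r(K_k)$ is always at most $k^2r^2$ times a fixed polynomial in $\log k$ and $\log r$. In a wide range of the parameters, the bounds of~\cite{AMSV} come within a factor $r^{O(1/k)}$ of this conjecture.

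\subsection{Main contributions}
Our main result determines the order of magnitude of $s_r(K_k)$ for every fixed clique.

\begin{theorem}[Main result]\label{thm:main1}
There are absolute constants $c_0,C>0$ such that, for all $r\ge2$ and $k\ge3$,
\begin{equation}\label{eq:main1}
c_0\, r^2\log r\;\le\; s_r(K_k)\;\le\; C k^3\log k\cdot r^2\log r .
\end{equation}
In particular, $s_r(K_k)=\Theta(r^2\log r)$ for every fixed $k\ge3$.
\end{theorem}

The order $r^2\log r$ is explained by the Erd\H{o}s--Rogers problem, which asks how large a $K_k$-free vertex set must exist in an $n$-vertex $K_{k+1}$-free graph. Morris, Sahasrabudhe and Verstra\"ete~\cite{MSV} recently showed that the answer is $\Theta(\sqrt{n\log n})$ for fixed $k$, and this is comparable to $n/r$ when $n$ has order $r^2\log r$. Their lower bound comes from a theorem of Joret, Micek, Reed and Smid~\cite{JMRS} on the clique chromatic number. Inserted into an argument of~\cite{FGLPS}, it quickly gives the lower bound in~\eqref{eq:main1}. The new part of Theorem~\ref{thm:main1} is the upper bound. For this a single extremal graph is not enough: we need $r$ of them, pairwise edge-disjoint and on the same vertex set.

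Our second result proves the conjecture of Bamberg, Bishnoi and Lesgourgues.

\begin{theorem}\label{thm:main2}
There is an absolute constant $C>0$ such that, for all $r\ge2$ and $k\ge3$,
\begin{equation}\label{eq:main2}
s_r(K_k)\;\le\; C(k\log k)^2(r\log r)^2 .
\end{equation}
If $k\ge1+\log r$, then moreover $s_r(K_k)\le C(k\log k)^2r^2\log r$.
\end{theorem}

Neither the power $k^2$ nor the power $r^2$ in~\eqref{eq:main2} can be lowered, by~\cite{BEL} and~\eqref{eq:main1}. We do not have a matching lower bound when $k$ and $r$ grow together; see Section~\ref{sec:conclusion}.

\subsection{Organization of the paper}
Section~\ref{sec:maintechnical} states two packing theorems, one for many colors and one for large cliques. They are proved in Sections~\ref{sec:many} and~\ref{sec:large}, which can be read independently. We derive Theorems~\ref{thm:main1} and~\ref{thm:main2} in Section~\ref{sec:deduce}, and discuss open problems in Section~\ref{sec:conclusion}.

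\subsection{Main technical results}\label{sec:maintechnical}
An \emph{$(r,k)$-packing} on $n$ vertices consists of pairwise edge-disjoint $K_{k+1}$-free graphs $G_1,\dots,G_r$ on a common $n$-vertex set, such that every set of at least $n/r$ vertices contains a $K_k$ in each $G_c$. By a theorem of~\cite{FGLPS}, recalled in Section~\ref{sec:deduce}, such a packing shows that $s_r(K_{k+1})\le n$.

\begin{theorem}[Main technical result]\label{thm:many}
There are constants $C_1,r_0>0$ such that, for all $r\ge r_0$ and $2\le k\le\log r$, there is an $(r,k)$-packing on at most $C_1k^3\log k\cdot r^2\log r$ vertices.
\end{theorem}

For fixed $k$ this gives $\Theta(\sqrt{n/\log n})$ edge-disjoint $K_{k+1}$-free graphs on $n$ vertices whose $K_k$-free sets all have size $O(\sqrt{n\log n})$. Previously this was known for $k=2$~\cite{GW}, and for one graph in place of a packing~\cite{MSV}.

The construction of each single graph uses known ingredients. Placing random complete $k$-partite graphs on the blocks of a set system is due to Dudek and R\"odl~\cite{DR}; see also Wolfovitz~\cite{Wol}. Overlaying two blow-ups, and removing triangles by an ordered rule, is the idea of Hefty, Horn, King and Pfender~\cite{HHKP}; see also~\cite{CJMPS,HHHKP}. For a single color the closest earlier work is~\cite{MSV}, and we claim no novelty for this general template.

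Our analysis follows the approach of Lichev, Mitsche and Warnke~\cite{LMW} to the clique chromatic number of $G_{n,p}$ near $p=n^{-1/2}$. They first show that every vertex set of a given size contains many tuples that are not `covered' by a common neighbor, and only then look for a clique among these tuples. To handle all vertex sets at once, they truncate large degrees and control the remainder by a separate counting argument. In our setting a pair is covered if it would create an unwanted triangle, or if another color could claim it. Lemmas~\ref{lem:colors} and~\ref{lem:paths} control these two obstructions, and they are what makes the packing possible.

For large $k$ no edges need to be removed. The next theorem is proved by a variant of the geometric constructions in~\cite{DR,HRS}, in which the size of a line and the number of lines through a point are chosen separately.

\begin{theorem}\label{thm:large}
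There are constants $C_2,k_0>0$ such that, for all $r\ge2$ and $k\ge\max\{k_0,\log r\}$, there is an $(r,k)$-packing on at most $C_2(k\log k)^2r^2\log r$ vertices.
\end{theorem}

All logarithms are natural. We use the following Chernoff bounds (see~\cite[Section~2.1]{JLR}): if $X$ is a sum of independent indicator variables with $\E X\le\nu$, and $y>0$, then
\begin{equation}\label{eq:chernoff}
\Pr(X\ge2\nu)\le e^{-\nu/3},\qquad \Pr(X\ge y)\le(e\nu/y)^y,\qquad \Pr(X\le \E X/2)\le e^{-\E X/8}.
\end{equation}

\section{Many colors: proof of Theorem~\ref{thm:many}}\label{sec:many}
Throughout this section, asymptotic notation and the term \emph{whp} (with probability $1-o(1)$) refer to $r\to\infty$, uniformly in $2\le k\le\log r$, and we assume that $r$ is sufficiently large. With $A:=10^9$ we set
\begin{equation}\label{def:size}
t:=\bigl\lceil Ak^3\log k\cdot r\log r\bigr\rceil,\qquad n:=10rt,\qquad m:=\bigl\lceil r^{1.8}\bigr\rceil,
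\end{equation}
as well as
\begin{equation}\label{def:blocks}
\theta:=\frac{12\log k}{t},\qquad \sigma:=k\theta,\qquad M:=\Bigl\lceil\frac{3t\log r}{\log k}\Bigr\rceil,\qquad D:=M\sigma,\qquad \delta:=r\sigma D .
\end{equation}
These parameters satisfy
\begin{equation}\label{eq:orders}
t,M=r^{1+o(1)},\qquad \sigma=r^{-1+o(1)},\qquad 36k\log r\le D\le37k\log r,\qquad \frac{400}{Ak}\le\delta\le\frac{450}{Ak}.
\end{equation}
We shall construct an $(r,k)$-packing on the vertex set $[n]$. The elements of $[m]$ are called \emph{points}. We first attach two points to every vertex, using a version of the projection lemma in~\cite{HHHKP}.

\begin{lemma}\label{lem:proj}
There are maps $\pi_1,\pi_2:[n]\to[m]$ such that
\begin{enumerate}[(i)]
\item every point has at most $2n/m$ preimages under each map, and
\item every set of $10t$ vertices contains a $t$-vertex set on which $\pi_1$ or $\pi_2$ is injective.
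\end{enumerate}
\end{lemma}
\begin{proof}
Choose all values independently and uniformly at random. Since $n/m=r^{0.2+o(1)}$, property~(i) fails with probability at most $2me^{-n/(3m)}=o(1)$. If~(ii) fails, then both images of some set of $10t$ vertices are contained in sets of $t$ points. This has probability at most
\[
\binom{n}{10t}m^{2t}(t/m)^{20t}\le\Bigl[(er)^{10}m^2(t/m)^{20}\Bigr]^t=r^{(10+3.6-16+o(1))t}=o(1).\qedhere
\]
\end{proof}

Fix such maps. For each \emph{side} $a\in\{1,2\}$ and \emph{color} $c\in[r]$ we take a \emph{family} $\cF_{a,c}$ of $M$ random \emph{blocks} $B_{a,c,1},\dots,B_{a,c,M}$. A block $B$ is the union of $k$ \emph{parts} $B^1,\dots,B^k\subseteq[m]$, where each point is put into each part with probability $\theta$, and all these choices are independent. Thus the events `$x\in B$' are independent, and each has probability at most $\sigma$. Blocks with different indices are regarded as distinct, even if they coincide as sets.

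Let $\Gamma_{a,c}$ be the graph on $[m]$ in which two distinct points are adjacent if some block of $\cF_{a,c}$ contains both. Define $\Gamma^{<i}_{a,c}$ in the same way from the blocks $B_{a,c,j}$ with $j<i$, and put $\Gamma_a:=\bigcup_{c\in[r]}\Gamma_{a,c}$. A point of $B=B_{a,c,i}$ is \emph{clean in $B$} if it lies in exactly one part of $B$ and has no $\Gamma^{<i}_{a,c}$-neighbor in $B$. We say that $B=B_{a,c,i}$ \emph{generates} a pair $uv$ of vertices if
\begin{enumerate}[(E1)]
\item $\pi_a(u)$ and $\pi_a(v)$ are clean in $B$ and lie in different parts of $B$;
\item $\pi_a(u)$ and $\pi_a(v)$ have distance at least three in $\Gamma^{<i}_{a,c}$;
\item $\pi_{3-a}(u)$ and $\pi_{3-a}(v)$ have distance at least three in $\Gamma_{3-a,c}$;
\item $\pi_b(u)$ and $\pi_b(v)$ are not adjacent in $\Gamma_{b,c'}$, for all $b\in\{1,2\}$ and $c'\ne c$.
\end{enumerate}
Let $G_c$ be the graph on $[n]$ formed by the pairs that are generated by a block of $\cF_{1,c}$ or $\cF_{2,c}$.

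\begin{lemma}\label{lem:free}
The graphs $G_1,\dots,G_r$ are pairwise edge-disjoint and $K_{k+1}$-free.
\end{lemma}
\begin{proof}
If $B_{a,c,i}$ generates $uv$, then $\pi_a(u)\pi_a(v)$ is an edge of $\Gamma_{a,c}$, and of $\Gamma^{<j}_{a,c}$ for all $j>i$. By (E2)--(E4), each pair is therefore generated by at most one block. In particular the graphs are edge-disjoint.

We claim that the three edges of any triangle in $G_c$ are generated by the same block. Two of them are generated on the same side $a$. The $\pi_a$-images of the ends of the third edge then have distance at most two in $\Gamma_{a,c}$, so by (E3) this edge is generated on side $a$ as well. Among the generating blocks, let $B=B_{a,c,i}$ have the largest index. If $B$ generates exactly one of the three edges, then this edge violates (E2). If $B$ generates exactly two, say $uv$ and $uv'$, then $\pi_a(v)$ and $\pi_a(v')$ both lie in $B$ and are adjacent in $\Gamma^{<i}_{a,c}$. So they are not clean, contrary to (E1). This proves the claim.

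It follows that all edges of a clique in $G_c$ are generated by one block. By (E1) the vertices of the clique are mapped to different parts of this block, so there are at most $k$ of them.
\end{proof}

It remains to find a $K_k$ of each color in every large vertex set, which we do in two steps. An ordered pair $(u,v)\in[n]^2$ is \emph{$c$-covered} if, for some $a\in\{1,2\}$, the points $\pi_a(u)$ and $\pi_a(v)$ are adjacent in $\Gamma_a$ or have distance at most two in $\Gamma_{a,c}$. This relation is symmetric, and every pair $(u,u)$ is $c$-covered. Let $\cD$ be the event that every block has at most $2\sigma m$ points, and that every point lies in at most $2D$ blocks of each family. By~\eqref{eq:chernoff} and~\eqref{eq:orders},
\begin{equation}\label{eq:D}
\Pr(\neg\cD)\le 2rMe^{-\sigma m/3}+2rme^{-D/3}=o(1).
\end{equation}

\begin{lemma}\label{lem:covered}
Whp the following event $\cC$ occurs: $\cD$ holds, and for every color $c$ and every $t$-vertex set $S$, at most $t^2/(8k)$ pairs in $S\times S$ are $c$-covered.
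\end{lemma}

\begin{lemma}\label{lem:cliques}
Whp, for every color $c$, every $t$-vertex set on which $\pi_1$ or $\pi_2$ is injective contains a $K_k$ in $G_c$.
\end{lemma}

Since $n/r=10t$, Lemmas~\ref{lem:proj}(ii), \ref{lem:free} and~\ref{lem:cliques} show that $G_1,\dots,G_r$ whp form an $(r,k)$-packing. By~\eqref{def:size} this gives Theorem~\ref{thm:many}. We prove Lemma~\ref{lem:covered} in Section~\ref{sec:covered}, and deduce Lemma~\ref{lem:cliques} from it in Section~\ref{sec:cliques}.

\subsection{Few covered pairs: proof of Lemma~\ref{lem:covered}}\label{sec:covered}
The maps $\pi_a$ need not be injective on $S$, so we work with weighted sets of points. Call a probability distribution $\mu$ on $[m]$ \emph{spread} if $\mu(x)\le20r/m$ for all $x\in[m]$. The next two lemmas correspond to the two ways of being covered.

\begin{lemma}\label{lem:colors}
Whp the following holds for both sides $a$ and all spread distributions $\mu$: two independent $\mu$-random points are adjacent in $\Gamma_a$ with probability at most $64\delta$.
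\end{lemma}

\begin{lemma}\label{lem:paths}
Whp the following holds for both sides $a$, all colors $c$ and all spread distributions $\mu$: two independent $\mu$-random points have distance at most two in $\Gamma_{a,c}$ with probability at most $20000\delta$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:covered} assuming Lemmas~\ref{lem:colors} and~\ref{lem:paths}]
Let $u$ be a uniformly random vertex of a $t$-vertex set $S$. By Lemma~\ref{lem:proj}(i), $\pi_a(u)$ takes each value with probability at most $2n/(mt)=20r/m$, so its distribution is spread. By~\eqref{eq:orders}, the proportion of $c$-covered pairs in $S\times S$ is thus at most
\[
2(64+20000)\delta\le\frac{2\cdot10^7}{Ak}\le\frac1{8k}.
\]
Together with~\eqref{eq:D} this proves the lemma.
\end{proof}

For Lemma~\ref{lem:colors} we take a union bound over sets of points. One block can contribute quadratically many pairs to such a set, so we truncate its contribution before computing an exponential moment.

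\begin{proof}[Proof of Lemma~\ref{lem:colors}]
Set $w:=\lfloor m/(20r)\rfloor$ and $\ell:=2\sigma m$. Fix a side $a$ and a set $W$ of $2w$ points. For each of the $rM$ blocks $B$ on side $a$, define
\[
Z_B:=\begin{cases}|B\cap W|^2&\text{if }2\le|B\cap W|\le\ell,\\ 0&\text{otherwise,}\end{cases}
\]
and let $Z$ be the sum of these independent variables. On $\cD$, the number of ordered pairs in $W\times W$ that are adjacent in $\Gamma_a$ is at most $Z$.

For $2\le j\le\ell$ we have $e^{j^2/\ell}-1\le j^2e^j/\ell$ and $\Pr(|B\cap W|=j)\le(2w\sigma)^j/j!$. Since $w\sigma=r^{-0.2+o(1)}$ and $2e^2<15$, it follows that
\[
\E e^{Z_B/\ell}\le1+\frac1\ell\sum_{j\ge2}\frac{j^2(2ew\sigma)^j}{j!}\le\exp\bigl(60w^2\sigma^2/\ell\bigr).
\]
As $rM\sigma^2=\delta$, we get $\E e^{Z/\ell}\le\exp(60\delta w^2/\ell)$. Markov's inequality now gives
\[
\Pr(Z\ge64\delta w^2)\le\exp\bigl(-4\delta w^2/\ell\bigr)=\exp\Bigl(-2w\cdot D\cdot\frac{rw}{m}\Bigr)\le r^{-6w},
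\]
where we used $D\ge72\log r$ and $rw/m=1/20-o(1)$. There are at most $2m^{2w}\le2r^{4w}$ choices of $a$ and $W$. By~\eqref{eq:D}, whp every set of $2w$ points therefore contains at most $64\delta w^2$ adjacent ordered pairs, on either side.

On this event, for any two $w$-point sets $W_1,W_2$, at most a $64\delta$-proportion of the pairs in $W_1\times W_2$ are adjacent. A spread distribution has all its atoms at most $1/w$, so it is a convex combination of uniform distributions on $w$-point sets. The lemma follows by bilinearity.
\end{proof}

Lemma~\ref{lem:paths} is more delicate, because $\mu$ can be concentrated on a few neighborhoods in $\Gamma_{a,c}$, each of which is a union of about $D$ blocks. We cut the blocks at a threshold weight. The heavy blocks turn out to be almost disjoint, and the light ones can be replaced by a small random sample. After that, only the intersections within small sets of blocks matter.

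\begin{proof}[Proof of Lemma~\ref{lem:paths}]
For a set $\cA$ of blocks, let $d_\cA(z)$ be the number of its members that contain the point $z$, and define its \emph{excess} by
\[
\exc(\cA):=\sum_{z\in[m]}\max\{d_\cA(z)-1,0\}.
\]
Set $R:=r^{0.01}$. Let $\cB$ be the event that $\exc(\cA)\le30|\cA|$ for every set $\cA$ of at most $R$ blocks from one family. For a fixed such $\cA$, the variables $d_\cA(z)$ are independent and satisfy $\Pr(d_\cA(z)=j)\le(R\sigma)^j$. With $y:=r^{0.1}$ we have $R\sigma y=o(1)$ and $mR^2\sigma^2y=r^{-0.08+o(1)}$, so
\[
\E y^{\exc(\cA)}\le\Bigl(1+\sum_{j\ge2}(R\sigma)^jy^{j-1}\Bigr)^m\le\exp\bigl(2mR^2\sigma^2y\bigr)\le2 .
\]
By Markov's inequality and a union bound, $\Pr(\neg\cB)\le2r\sum_{h\ge1}M^h\cdot2r^{-3h}=o(1)$. For the rest of the proof we fix an outcome in $\cB\cap\cD$, a family $\cF=\cF_{a,c}$ and a spread distribution $\mu$.

Set $\beta:=40r\sigma$ and $\tau:=\beta/(2D)$. Then $D\beta=40\delta$, and~\eqref{eq:orders} gives $\beta\le1$ and $2D/\tau\le(\log r)^9$. The event $\cD$ implies that
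\begin{equation}\label{eq:mu}
\max_{B\in\cF}\mu(B)\le\beta\qquad\text{and}\qquad\sum_{B\in\cF}\mu(B)\le2D .
\end{equation}
Give each $B\in\cF$ the weight $\omega_B:=\max\{\mu(B),\tau\}\le\beta$, and let $\cH:=\{B\in\cF:\mu(B)\ge\tau\}$ be the set of heavy blocks. By~\eqref{eq:mu} we have $|\cH|\le2D/\tau\le R$, so $\cB$ gives
\begin{equation}\label{eq:heavy}
\sum_{B\in\cH}\omega_B=\sum_{z\in[m]}\mu(z)d_\cH(z)\le1+\frac{20r}{m}\exc(\cH)\le2 .
\end{equation}

We next derive a weighted form of $\cB$. For $\cA\subseteq\cF$, let $\omega_\cA(z)$ be the sum of the weights of the blocks in $\cA$ that contain $z$. Let $f_\cA(z)$ be the same sum with one largest term removed, where $f_\cA(z):=0$ if the sum is empty. If $|\cA|\le R$, then integrating over level sets yields
\begin{equation}\label{eq:layer}
\sum_{z\in[m]}f_\cA(z)=\int_0^\infty\exc\bigl(\{B\in\cA:\omega_B>\lambda\}\bigr)\,d\lambda\le30\sum_{B\in\cA}\omega_B .
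\end{equation}

Let $Q_\cA$ be the sum of $\omega_B\omega_{B'}$ over all ordered pairs of distinct blocks $B,B'\in\cA$ with $B\cap B'\ne\emptyset$. The pairs that share a given point $z$ contribute at most
\[
\omega_\cA(z)^2-\bigl(\omega_\cA(z)-f_\cA(z)\bigr)^2\le2\omega_\cA(z)f_\cA(z).
\]
The heavy blocks through $z$ have total weight at most $f_\cH(z)+\beta$, and the other blocks through $z$ have total weight at most $2D\tau=\beta$. Hence $\omega_\cA(z)\le f_\cH(z)+2\beta$. Since also $f_\cA(z)\le2D\beta$, we obtain
\[
\omega_\cA(z)f_\cA(z)\le2D\beta f_\cH(z)+2\beta f_\cA(z).
\]
We sum over $z$, and apply~\eqref{eq:layer} to both $\cH$ and $\cA$. In view of~\eqref{eq:heavy}, this gives
\begin{equation}\label{eq:QA}
Q_\cA\le240D\beta+120\beta\sum_{B\in\cA}\omega_B\qquad\text{whenever }|\cA|\le R .
\end{equation}

Now choose $\cA$ at random, including each $B\in\cF$ independently with probability $\mu(B)/\omega_B$. By~\eqref{eq:mu} we have $\E\sum_{B\in\cA}\omega_B\le2D$ and $\E|\cA|\le2D/\tau\le(\log r)^9$. In particular $\Pr(|\cA|>R)\le e^{-R}$ by~\eqref{eq:chernoff}. Since $Q_\cA\le M^2$ always holds, inequality~\eqref{eq:QA} shows that
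\[
Q:=\sum_{\substack{B,B'\in\cF\text{ distinct}\\ B\cap B'\ne\emptyset}}\mu(B)\mu(B')=\E Q_\cA\le480D\beta+M^2e^{-R}.
\]

Finally, two points at distance at most two in $\Gamma_{a,c}$ are equal, or lie in a common block of $\cF$, or lie in two distinct intersecting blocks of $\cF$. By~\eqref{eq:mu}, the probability in the lemma is therefore at most
\[
\frac{20r}{m}+\sum_{B\in\cF}\mu(B)^2+Q\le482D\beta+\frac{20r}{m}+M^2e^{-R}.
\]
Here $482D\beta=19280\delta$, and the last two terms are $o(\delta)$ because $\delta\ge400/(A\log r)$.
\end{proof}

\subsection{Cliques of uncovered pairs: proof of Lemma~\ref{lem:cliques}}\label{sec:cliques}
We reveal the blocks of one family in order, as is done for single edges in~\cite{HHHKP}. As long as few pairs are covered, every new block is likely to generate a $K_k$ in a given vertex set.

\begin{proof}[Proof of Lemma~\ref{lem:cliques}]
Fix a color $c$, a side $a$, and a $t$-vertex set $S$ on which $\pi_a$ is injective. Write $B_i:=B_{a,c,i}$. We first reveal all families other than $\cF_{a,c}$, and then $B_1,\dots,B_M$ one at a time, together with their parts. Let $\cC_i$ be the event that the conditions defining $\cC$ hold when $B_i,\dots,B_M$ are replaced by empty blocks. This event is determined before $B_i$ is revealed, and $\cC\subseteq\cC_i$ by monotonicity. Let $\cN_i$ be the event that the pairs generated by $B_i$ contain no $K_k$ inside $S$. By (E1)--(E4), it is determined once $B_i$ is revealed. We claim that
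\begin{equation}\label{eq:step}
\Pr(\cN_i\mid\text{the blocks revealed before }B_i)\le1/k\qquad\text{on the event }\cC_i .
\end{equation}

To prove this, condition on a history in $\cC_i$, and call a pair \emph{covered} if it is $c$-covered with respect to the blocks revealed so far. Every pair that is not covered satisfies (E2)--(E4) for $B_i$. Let $T$ be the set of vertices in $S$ that form a covered pair with at most $t/(4k)$ vertices of $S$. Since at most $t^2/(8k)$ pairs in $S\times S$ are covered, we have $|T|\ge t/2$.

We reveal the parts $B_i^1,\dots,B_i^k$ in turn, and try to choose $u_1,\dots,u_k\in T$ with $\pi_a(u_j)\in B_i^j$ so that no two of them form a covered pair. Once $u_1,\dots,u_{j-1}$ are chosen, at least $t/2-k\cdot t/(4k)=t/4$ vertices of $T$ form a covered pair with none of them. These candidates have distinct images under $\pi_a$, so $B_i^j$ misses all the images with probability at most $e^{-\theta t/4}=k^{-3}$. Hence the procedure fails with probability at most $k^{-2}\le1/(2k)$.

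On $\cC_i$, the graph $\Gamma^{<i}_{a,c}$ has maximum degree at most $4D\sigma m$. The probability that some point of $\pi_a(S)$ lies in $B_i$ without being clean is thus at most
\[
t\sigma^2(1+4D\sigma m)=r^{-0.2+o(1)}\le1/(2k).
\]
If neither of these two failures occurs, then $B_i$ generates all pairs among $u_1,\dots,u_k$. This proves~\eqref{eq:step}.

Applying~\eqref{eq:step} successively for $i=M,M-1,\dots,1$, we obtain
\[
\Pr\bigl(\cC\text{ holds and }G_c[S]\text{ is $K_k$-free}\bigr)\le\Pr\Bigl(\bigcap_{i\in[M]}(\cC_i\cap\cN_i)\Bigr)\le k^{-M}\le r^{-3t}.
\]
There are at most $2r\binom nt\le2r(10er)^t=o(r^{3t})$ choices of $c$, $a$ and $S$. Since $\cC$ holds whp by Lemma~\ref{lem:covered}, the proof is complete.
\end{proof}

\section{Large cliques: proof of Theorem~\ref{thm:large}}\label{sec:large}
In this section the parameters are chosen afresh. Asymptotic notation and `whp' now refer to $k\to\infty$, uniformly in $2\le r\le e^k$, and we assume that $k$ is sufficiently large. Set
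\begin{equation}\label{def:large}
\varepsilon:=e^{-22},\qquad \ell:=\lceil16rk\log k\rceil,\qquad \rho:=\varepsilon k/\ell .
\end{equation}
By Bertrand's postulate there is a prime $q$ such that $D:=\rho q$ satisfies $32k\log r\le D\le64k\log r$. Then $q\ge\ell$, and
\[
n:=\ell q\le64\varepsilon^{-1}\ell^2\log r=O\bigl((k\log k)^2r^2\log r\bigr).
\]
We shall use the crude estimates
\begin{equation}\label{eq:crude}
n\le(rk)^3,\qquad q\le(rk)^2,\qquad \rho\le\frac1{r\log k}\le\frac1{er},\qquad \rho^{\log k}\le\frac1{rk}.
\end{equation}

Fix a set $I\subseteq\mathbb F_q$ of size $\ell$, and take the vertex set $V:=I\times\mathbb F_q$. A \emph{line} is one of the $q^2$ sets $\{(x,ax+b):x\in I\}$ with $a,b\in\mathbb F_q$. Every line has $\ell$ vertices, every vertex is on $q$ lines, and two vertices are on at most one common line. Independently, each line receives each color $c\in[r]$ with probability $\rho$, and stays uncolored with probability $1-r\rho$. Let $H_c$ be the graph that joins two vertices if they lie on a common line of color $c$.

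\begin{lemma}\label{lem:lines}
Whp the following statements hold for every color $c$.
\begin{enumerate}[(i)]
\item There are at most $2Dq$ lines of color $c$, and every vertex is on at least $D/2$ of them.
\item Every $K_{k+1}$ in $H_c$ is contained in a line.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:large} assuming Lemma~\ref{lem:lines}]
Fix a coloring of the lines as in the lemma. For every line $L$ and vertex $v\in L$, choose a label of $v$ on $L$ from $[k]$, independently and uniformly at random. Let $G_c$ join two vertices if they lie on a common line of color $c$ and have different labels on it. These graphs are edge-disjoint. They are $K_{k+1}$-free by Lemma~\ref{lem:lines}(ii), since among any $k+1$ vertices of a line two have the same label.

Fix a color $c$ and a set $S$ of $t:=\lceil n/r\rceil\ge16qk\log k$ vertices. Call a line $L$ of color $c$ \emph{rich} if $|L\cap S|\ge2k\log k$. By Lemma~\ref{lem:lines}(i),
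\[
\sum_{L\text{ rich}}|L\cap S|\ge Dt/2-2Dq\cdot2k\log k\ge Dt/4 .
\]
On a rich line $L$, some label is missing from $L\cap S$ with probability at most $ke^{-|L\cap S|/k}\le e^{-|L\cap S|/(2k)}$. If no label is missing, then $G_c[L\cap S]$ contains a $K_k$. Different lines are labeled independently, so
\[
\Pr\bigl(G_c[S]\text{ is $K_k$-free}\bigr)\le e^{-Dt/(8k)}\le r^{-4t}.
\]
There are at most $r(er)^t\le r^{3t+1}$ choices of $c$ and $S$. Hence $G_1,\dots,G_r$ whp form an $(r,k)$-packing.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lines}]
By~\eqref{eq:chernoff} and~\eqref{eq:crude}, statement~(i) fails with probability at most $re^{-Dq/3}+rne^{-D/8}\le2k^3r^{4-4k}=o(1)$. For~(ii), set $g:=\lceil10\log k\rceil+1$ and $h:=k/(10\log k)^2$. We claim that whp the following hold for every color $c$.
\begin{enumerate}[(a)]
\item Every $K_g$ in $H_c$ has three vertices on a common line.
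\item For every line $L$, any four distinct vertices outside $L$ have fewer than $h+6$ common $H_c$-neighbors in $L$.
\item For every line $L$, any vertex outside $L$ has fewer than $k/2$ neighbors in $L$ in the graph $H_c$.
\end{enumerate}

A clique violating~(a) needs $\binom g2$ distinct lines of color $c$. By~\eqref{eq:crude}, the probability that~(a) fails is thus at most $r(n\rho^{(g-1)/2})^g\le r(rk)^{-2g}=o(1)$.

For~(b), fix $c$, $L$ and the four vertices. At most six vertices of $L$ lie on a line through two of the four. Any other vertex of $L$ can be a common neighbor only if four distinct lines through it have color $c$, and different vertices of $L$ need disjoint sets of lines. The number of these other common neighbors is therefore a sum of independent indicators with mean at most $\ell\rho^4=\varepsilon k\rho^3$. By~\eqref{eq:chernoff} and~\eqref{eq:crude}, it is at least $h$ with probability at most
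\[
\bigl(100e\varepsilon\rho^3(\log k)^2\bigr)^h\le\rho^h\le(rk)^{-h/\log k}\le(rk)^{-20}.
\]
This suffices for a union bound over the at most $rq^2n^4\le(rk)^{17}$ choices.

In the same way, the number of neighbors in~(c) is a sum of independent indicators with mean at most $\ell\rho=\varepsilon k$. It is at least $k/2$ with probability at most $(2e\varepsilon)^{k/2}\le e^{-10k}$. Since $r\le e^k$, there are at most $rq^2n\le(rk)^8\le e^{9k}$ choices, and the claim follows.

Now assume (a)--(c), and let $K$ be the vertex set of a $K_{k+1}$ in $H_c$. Take a maximal subset of $K$ with no three vertices on a line. It has fewer than $g$ vertices by~(a), and the lines through its pairs cover $K$ by maximality. So some line $L$ contains at least $k/\binom g2\ge k/(60(\log k)^2)\ge h+6$ vertices of $K$. By~(b), at most three vertices of $K$ lie outside $L$. But then $|K\cap L|\ge k-2\ge k/2$, and~(c) forces $K\subseteq L$.
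\end{proof}

\section{Main contributions: proof of Theorems~\ref{thm:main1} and~\ref{thm:main2}}\label{sec:deduce}
We use two published results. The first is the characterization of $s_r(K_{k+1})$ due to Fox, Grinshpun, Liebenau, Person and Szab\'o.

\begin{theorem}[\cite{FGLPS}]\label{thm:FGLPS}
For all $r,k\ge2$, the number $s_r(K_{k+1})$ is the smallest $n$ for which there are pairwise edge-disjoint $K_{k+1}$-free graphs $G_1,\dots,G_r$ on $[n]$ with the following property: for every partition of $[n]$ into possibly empty sets $V_1,\dots,V_r$, some $G_c[V_c]$ contains a $K_k$.
\end{theorem}

The second is the bound of Joret, Micek, Reed and Smid on the clique chromatic number.

\begin{theorem}[\cite{JMRS}]\label{thm:JMRS}
There is a constant $C_3\ge1$ such that the vertices of any graph on $N\ge2$ vertices can be colored with at most $C_3\sqrt{N/\log N}$ colors so that no inclusion-maximal clique with at least two vertices is monochromatic.
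\end{theorem}

It is convenient to prove the bounds for $s_r(K_{k+1})$ with $k\ge2$. The stated bounds then follow by shifting $k$.

\subsection{The upper bounds}
\begin{proof}[Proof of Theorem~\ref{thm:main2} and of the upper bound in Theorem~\ref{thm:main1}]
Every partition of $[n]$ into $r$ sets has a part of size at least $n/r$. By Theorem~\ref{thm:FGLPS}, an $(r,k)$-packing on $n$ vertices therefore gives $s_r(K_{k+1})\le n$. Theorems~\ref{thm:many} and~\ref{thm:large} now yield an absolute constant $C'$ such that
\begin{equation}\label{eq:cases}
s_r(K_{k+1})\le C'r^2\log r\cdot
\begin{cases}
k^3\log k&\text{if }k<\log r,\\
(k\log k)^2&\text{if }k\ge\log r.
\end{cases}
\end{equation}
Indeed, the two theorems miss only the finitely many pairs $(r,k)$ with $k<\log r<\log r_0$ or $\log r\le k<k_0$, and these are absorbed by increasing $C'$. The upper bound in~\eqref{eq:main1} follows since $\log k\le k$. Inequality~\eqref{eq:main2} follows since $k^3\le k^2\log r$ in the first case. The last assertion of Theorem~\ref{thm:main2} is the second case of~\eqref{eq:cases}.
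\end{proof}

\subsection{The lower bound}
The following argument combines the greedy procedure of~\cite{FGLPS} with the use of Theorem~\ref{thm:JMRS} in~\cite{MSV}.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main1}]
In a $K_{k+1}$-free graph every $K_k$ is an inclusion-maximal clique. By Theorem~\ref{thm:JMRS}, such a graph on $N\ge2$ vertices thus has a $K_k$-free set of at least $C_3^{-1}\sqrt{N\log N}$ vertices.

Set $c_0:=(12C_3)^{-2}$, and let $G_1,\dots,G_r$ be $K_{k+1}$-free graphs on $[n]$, where $n\le c_0r^2\log r$. For $c=1,\dots,r$ in turn, remove from the remaining vertices a largest set $V_c$ for which $G_c[V_c]$ is $K_k$-free. If $N\ge\sqrt r$ vertices remain before a step, then this step decreases $\sqrt N$ by at least
\[
\frac{\sqrt{N\log N}}{2C_3\sqrt N}\ge\frac{\sqrt{\log r}}{3C_3}.
\]
There are hence at most $3C_3\sqrt{n/\log r}\le r/4$ such steps. Afterwards fewer than $\sqrt r\le3r/4$ vertices remain, and each further step removes at least one of them until none is left. So $V_1,\dots,V_r$ partition $[n]$, and Theorem~\ref{thm:FGLPS} gives $s_r(K_{k+1})>c_0r^2\log r$.
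\end{proof}

\section{Concluding remarks}\label{sec:conclusion}
Theorem~\ref{thm:main1} settles the dependence of $s_r(K_k)$ on $r$ for fixed $k$. Theorem~\ref{thm:main2} is sharp up to logarithmic factors in each parameter separately, but we do not know whether the product $k^2r^2$ is necessary.

\begin{problem}
Determine $s_r(K_k)$ up to logarithmic factors when $r$ and $k$ both tend to infinity. In particular, is $s_k(K_k)=k^{4+o(1)}$?
\end{problem}

The third factor of $k$ in Theorem~\ref{thm:many} has a clear origin. The greedy choice in the proof of Lemma~\ref{lem:cliques} needs the proportion of covered pairs to be $O(1/k)$, so all colors together can use only an $O(1/k)$-proportion of the pairs. The construction of Section~\ref{sec:large} has no such restriction, since its colors are edge-disjoint from the outset. This suggests that the second case of~\eqref{eq:cases} should extend to all values of the parameters.

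\begin{conjecture}
There is an absolute constant $C>0$ such that $s_r(K_k)\le C(k\log k)^2r^2\log r$ for all $r\ge2$ and $k\ge3$.
\end{conjecture}

\end{document}
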